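\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathbf N}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bv}{\mathbf v}
\newcommand{\bV}{\mathbf V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
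\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\vol}{vol}

\title{Prime values of linear forms, quadratic forms and determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F_1,\dots,F_k$ be irreducible linear or quadratic forms in $d$ variables with pairwise distinct radicals. We prove the Bateman--Horn asymptotic for this system, with no restriction on the number of quadratic forms, their ranks or their signatures. The system may also contain translates of such forms and determinants of any size. This extends a theorem of Achenjang and Woo on linear polynomials and one definite quadratic form in two variables, and slightly sharpens its error term.

As applications, we find arbitrarily large sets of primes in which every subset of size at least two has prime mean and prime mean square, and integer matrices all of whose minors are prime up to fixed factors.
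\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

How many polynomials in a fixed number of variables can be shown to be prime at once? The heuristic of Bateman and Horn \cite{BH} predicts that only congruences can stand in the way. We state it in weighted form, with $\Lambda(-n)=\Lambda(n)$ and $\Lambda(0)=0$; compare \cite[Appendix A]{DS}.

\begin{conj}[Multivariate Bateman--Horn]\label{conj}
Let $F_1,\dots,F_k\in\Z[x_1,\dots,x_d]$ be irreducible over $\Q$ and pairwise non-proportional. For convex $\Omega\subset[-N,N]^d$,
\[
\sum_{x\in\Omega\cap\Z^d}\prod_{i=1}^k\Lambda(F_i(x))=\fS\vol(\Omega)+o(N^d),\qquad
\fS=\prod_p\frac{\#\{x\in\F_p^d:F_1\cdots F_k(x)\ne0\}}{p^d(1-1/p)^k}.
\]
\end{conj}

The circle method applies when $d$ is large in terms of the number and degrees of the polynomials; see for instance \cite{DS}. Kotsovolis and Woo \cite{KW} treat a single determinant, and related invariants, by homogeneous dynamics. Additive combinatorics allows $k$ to be arbitrary with $d$ fixed. Green, Tao and Ziegler \cite{GT2,GTZ} settled linear systems with pairwise independent homogeneous parts, and Kai \cite{Kai} proved the analogue over number fields. Green and Sawhney \cite{GS} handled $x,y,x^2+ny^2$. The closest earlier result is that of Achenjang and Woo \cite[Theorem A]{AW}, who allow any number of linear polynomials in two variables together with one translated norm form of an imaginary quadratic field.

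Here we allow arbitrarily many nonlinear polynomials. The \emph{radical} of $F$ is the subspace
\[
\rad F=\{u\in\Q^d:F(x+u)=F(x)\text{ identically}\}.
\]
Call $F\in\Z[x_1,\dots,x_d]$ \emph{standard} if $F=\lambda P(\psi(x))+c$, where $\lambda\in\Q^\times$, $c\in\Q$, the map $\psi:\Q^d\to\Q^r$ is affine and surjective, and one of the following holds:
\begin{itemize}
\item[(L)] $r=1$ and $P(y)=y$;
\item[(B)] $r=2$, $P$ is a quadratic form irreducible over $\Q$, and $c=0$;
\item[(Q)] $r\ge3$ and $P$ is a nondegenerate quadratic form;
\item[(D)] $r=n^2$ with $n\ge3$, and $P$ is the $n\times n$ determinant.
\end{itemize}
Such an $F$ is irreducible over $\Q$, and $\rad F$ is the kernel of the linear part $\dot\psi$. Every irreducible form of degree one or two is standard.

\begin{thma}\label{thmA}
Let $F_1,\dots,F_k$ be standard polynomials with pairwise distinct radicals. Then, for $N\ge3$ and convex $\Omega\subset[-N,N]^d$,
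\[
\sum_{x\in\Omega\cap\Z^d}\prod_{i=1}^k\Lambda(F_i(x))=\fS\vol(\Omega)+O_{F_1,\dots,F_k}\Big(\frac{N^d\log\log N}{\log N}\Big).
\]
If no $F_i$ has type \textup{(B)}, the error is $O_A(N^d(\log N)^{-A})$ for every $A$. We have $\fS>0$ unless some prime divides every value of $F_1\cdots F_k$.
\end{thma}

For linear systems our hypothesis is exactly that of Green, Tao and Ziegler. Radicals may contain one another. For $d=2$, partial summation recovers \cite[Theorem A]{AW} with $(\log\log X)^2$ improved to $\log\log X$, and the quadratic form may now be indefinite. For each fixed $d\ge3$ the number of quadratic forms is unlimited.

\begin{rem}
We do not treat equal radicals. That case contains the twin prime problem and, among homogeneous systems, the problem of two binary quadratic forms in the same two variables. Nor do we treat non-standard quadratics such as $x^2+y^2+1$ or $x^2+y^2+z$.
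\end{rem}

Our first application is a quadratic counterpart to results of Balog \cite{Ba} and Granville \cite{Gr} on primes with prime averages.

\begin{thma}\label{thmB}
For each $m\ge2$ there are infinitely many sets of $m$ primes $p_1,\dots,p_m$ such that $|I|^{-1}\sum_{i\in I}p_i$ and $|I|^{-1}\sum_{i\in I}p_i^2$ are prime for every $I\subset\{1,\dots,m\}$ with $|I|\ge2$.
\end{thma}

The second involves polynomials of unbounded degree. Here primes may have either sign.

\begin{thma}\label{thmC}
The $n\times n$ integer matrices whose principal minors are all prime are Zariski dense. If $M_0$ is an integer matrix with no vanishing minor, the same holds for the integer matrices each of whose minors is a prime times the corresponding minor of $M_0$.
\end{thma}

\part{Prime values of standard polynomials}

\section{Proof outline}

As in \cite{GS,AW}, we replace the von Mangoldt weights by Cram\'er models one at a time. Those papers replace only the weights on the linear polynomials, and evaluate what is left by the prime ideal theorem. With several nonlinear polynomials, their weights must be replaced too.

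We begin with the smallest radical. Every remaining weight is constant along some direction in which the current polynomial $F$ varies. It therefore suffices to show that $\Lambda\circ F$ is close to its model in a box norm along an \emph{arbitrary} list of lines. There are two mechanisms for this.

For type (B), we work in a quadratic field and let $S$ be an average of dilations by small prime ideals. A Type II estimate shows that a convolution $\alpha*\beta$ is uniform along lines whenever its long factor $\beta$ is Gowers uniform. We apply $1-S$ to a Vaughan-type identity. This operator commutes with convolution and makes each long factor uniform. Nearly balanced products are discarded by an upper bound sieve, following \cite{DFI,GS}.

For types (Q) and (D), we use only that $g(P(y))$ is invariant under rational symmetries of $P$. An argument modelled on the Daboussi--K\'atai criterion \cite{Ka} shows that a function correlating with $g\circ P$ also correlates with one of its own images under a symmetry. Concatenating the two sets of directions turns lines into planes, and eventually into the whole space.

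\section{Background and notation}

Let $N$ be a large integer, write $[\pm X]=\Z\cap[-X,X]$, and put
\[
L=\log N,\quad w=\exp(L^{1/10}),\quad W=\prod_{p<w}p,\quad \Lambda_w(n)=\frac W{\varphi(W)}1_{(n,W)=1},\quad\Lambda^\flat=\Lambda-\Lambda_w.
\]
Implied constants depend on the $F_i$ and on data fixed in terms of them. Multiplicative constants may also depend on the exponents $A,J$ chosen later, but \emph{implied exponents never do}. We write
\[
X\lesssim Y\quad\text{if}\quad X\ll L^{O(1)}\big(Y+e^{-\sqrt L}\big)^c\ \text{ for some fixed }c>0.
\]
This relation is transitive. The symbol $\|f\|_m$ denotes the normalized $L^m$ norm on the box under discussion. A function on $\Z^r$ is \emph{tame} if $\|f\|_4\ll L^{O(1)}$ on every box $[\pm CN]^r$ with $C$ fixed.

Let $K$ be $\Q$ or a quadratic field, with ideal norm $\Nm$, and let $\fc$ be a fixed fractional ideal with a fixed basis. We regard a function $\beta$ of integral ideals as the function $z\mapsto\beta(z\fc^{-1})$ on the lattice $\fc$, vanishing at $0$. We put $\Lambda_w(\fn)=\Lambda_w(\Nm\fn)$, and call $\beta$ \emph{divisor-bounded} if $\beta\ll L^{O(1)}\tau^{O(1)}$. Each ideal arises from $O(L)$ points of size $N^{O(1)}$, so such a $\beta$ satisfies $\|\beta\|_m\ll L^{O_m(1)}$.

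For $f$ supported in $[\pm O(M)]^n$ and probability measures $\mu_j$ on $\Z^n$, the Gowers and Gowers--Peluse norms at scale $M$ are given by
\begin{align*}
\|f\|_{U^t}^{2^t}&=M^{-n(t+1)}\sum_{b,h_1,\dots,h_t}\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}f(b+\omega\cdot h),\\
\|f\|_{\mu_1,\dots,\mu_s}^{2^s}&=M^{-n}\sum_b\E_{x_j^0,x_j^1\sim\mu_j}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(b+x_1^{\omega_1}+\dots+x_s^{\omega_s}),
\end{align*}
where $\mathcal C$ is complex conjugation. Put $\|f\|_{U^t[M]}=\|f1_{[\pm M]^n}\|_{U^t}$. This is $O(\|f\|_{2^t})$, increases with $t$ up to constants, and for $t\ge2$ is unchanged on multiplying $f$ by a character. Our main input on primes is the following theorem, which rests on \cite{LSS}.

\begin{thm}[Leng \cite{Le}, Kai \cite{Kai}]\label{Kai}
Fix $K,\fc,t,A$. For $N^{1/3}\le M\le N^{O(1)}$ we have $\|\Lambda_K-\Lambda_w\|_{U^t[M]}\ll L^{-A}$ on $\fc$.
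\end{thm}

Kai permits any sieving level between $\exp((\log M)^{1/100})$ and $\exp((\log M)^{1/3})$. His model differs from ours by a constant factor $1+O(e^{-c\sqrt{\log w}})$, which is harmless.

Let $h=(h_1,\dots,h_s)$ range over a product of finite sets. A \emph{cut function} is a product $b_1(h)\cdots b_s(h)$ in which $|b_j|\le1$ and $b_j$ does not depend on $h_j$. For any cut function $b$, repeated Cauchy--Schwarz gives
\begin{equation}\label{box}
|\E_h\Phi(h)b(h)|\le\|\Phi\|_\square,\qquad\|\Phi\|_\square^{2^s}=\E_{h^0,h^1}\prod_\omega\mathcal C^{|\omega|}\Phi(h_1^{\omega_1},\dots,h_s^{\omega_s}).
\end{equation}
We always take $s\ge2$, so that characters and indicators of product sets can be absorbed into $b$.

\begin{defn}
Fix nonzero $v_1,\dots,v_s\in\Z^r$ and a large constant $R$. Put
\[
[f]=[f]_\bv=\E_{y\in[\pm RN]^r}\sup_{b\text{ cut}}\big|\E_{h\in[\pm N]^s}f(y+h_1v_1+\dots+h_sv_s)\,b(h)\big|.
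\]
Let $\cB=[\pm R'N]^r$ be a box containing all the arguments of $f$ that occur here.
\end{defn}

This is a seminorm, and $[f]\ll\|f\|_1$ on $\cB$.

\begin{lemma}\label{vN}
Let $f$ be tame.
\begin{itemize}
\item[(a)] For convex $\Omega\subset\mathbb R^r$ we have $[1_\Omega f]\lesssim[f]$.
\item[(b)] Let $\psi:\Z^d\to\Z^r$ be a fixed affine map of rank $r$, and let $u_l\in\Z^d$ be fixed with $\dot\psi u_l=v_l$. Let $g_l$ be invariant under translation by $u_l$, with $g_1$ tame and $g_2,\dots,g_s\ll L^{O(1)}$. Uniformly in $\xi$ and in convex $\Omega\subset[-N,N]^d$,
\[
N^{-d}\Big|\sum_{x\in\Omega\cap\Z^d}e(\xi\cdot x)f(\psi x)\prod_lg_l(x)\Big|\lesssim[f].
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (b), let $N^{-1/2}\le\eta\le1$. Replace $\Omega$ by the union $\Omega'$ of the grid cubes of side $\lceil\eta N\rceil$ that it contains; this loses $O(\eta N^d)$ points. Replace $g_1$ by zero where $|g_1|>1/\eta$. By H\"older's inequality these changes cost $L^{O(1)}\eta^{1/2}$.

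Now substitute $x+\sum h_lu_l$ for $x$ and average over $h\in[\pm N]^s$. Only $|x|\ll N$ contribute. Expand $1_{\Omega'}$ in characters, using $\int|\widehat{1_{\Omega'}}|\ll(L/\eta)^d$. The factor $g_l$ does not depend on $h_l$, and each $y$ equals $\psi x$ for $O(N^{d-r})$ of these $x$. The total is thus $\ll L^{O(1)}(\eta^{1/2}+\eta^{-d-1}[f])$, and we optimize $\eta$. The same approximation and expansion of $1_\Omega$ prove (a).
\end{proof}

\section{Decomposing the count}

If a prime $p$ divides every value of $F_1\cdots F_k$, then $\fS=0$, and only the $O(LN^{d-1})$ points at which some $|F_i|$ is a power of $p$ contribute. We assume from now on that there is no such prime. Order the polynomials so that $\dim\rad F_i$ is nondecreasing. The sum in Theorem \ref{thmA} is $\mathcal M+\sum_j\mathcal S_j$, where
\[
\mathcal M=\sum_{x\in\Omega\cap\Z^d}\prod_i\Lambda_w(F_i(x)),\qquad
\mathcal S_j=\sum_{x\in\Omega\cap\Z^d}\Lambda^\flat(F_j(x))\prod_{i<j}\Lambda_w(F_i(x))\prod_{i>j}\Lambda(F_i(x)).
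\]
The theorem is a consequence of the next two statements.

\begin{prop}\label{main}
We have $\fS>0$ and $\mathcal M=\fS\vol(\Omega)+O_A(N^dL^{-A})$.
\end{prop}

\begin{prop}\label{error}
If $F_j$ has type \textup{(B)} then $\mathcal S_j\ll N^d(\log L)/L$. Otherwise $\mathcal S_j\ll_AN^dL^{-A}$.
\end{prop}

The substance of Proposition \ref{error} is the following uniformity statement, proved in \S\ref{secB} and \S\ref{secsym}.

\begin{prop}\label{key}
For each $j$ there is an affine map $\psi:\Z^d\to\Z^r$ of rank $r$, with $\ker\dot\psi=\Z^d\cap\rad F_j$, such that for all fixed $\bv$ and $A$ we can write $\Lambda^\flat\circ F_j=(f+E)\circ\psi$ with $f$ tame and $[f]_\bv\ll L^{-A}$. Here $E=0$ unless $F_j$ has type \textup{(B)}, in which case
\begin{equation}\label{Ebound}
\sum_{x\in[\pm N]^d}|E(\psi x)|\prod_{i<j}\Lambda_w(F_i(x))\prod_{i>j}\Lambda(F_i(x))\ll\frac{N^d\log L}L.
\end{equation}
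\end{prop}

We must also deal with the models already inserted. Fix $t\ge s$ and a nonconstant $P\in\Z[y_1,\dots,y_r]$. A \emph{Type I sum for $P$} is a function
\[
f(y)=\sum_\iota c_\iota\prod_{p\mid q_\iota}1_{E_{\iota,p}}(y\bmod p),\qquad \sum_{q_\iota=q}|c_\iota|\ll L^{O(1)}\tau(q)^{O(1)},
\]
where each $q_\iota\le N^{2^{-t-6}}$ is squarefree and $E_{\iota,p}\subset\{y\in\F_p^r:P(y)=0\}$. Let $f^{\le Q}$ be the part of its Fourier expansion made up of characters of order at most $Q$.

\begin{prop}[Type I]\label{typeI}
Suppose no irreducible factor of $P$ has any $v_l$ in its radical. If $f$ is a Type I sum for $P$, then $f$ and $f^{\le Q}$ are tame, uniformly in $Q\ge1$, and
\[
[f-f^{\le Q}]_\bv+\|f-f^{\le Q}\|_{U^t[M]}\lesssim1/Q\qquad(N^{1/3}\le M\ll N).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{error}]
For $i<l$ we have $\rad F_l\not\subset\rad F_i$. So for $2\le l\le k$ there is an integer vector $u_l\in\rad F_l$ outside $\bigcup_{i<l}\rad F_i$. Add two vectors $u_{k+1},u_{k+2}$ outside all the radicals, to which we attach the weight $1$. Apply Proposition \ref{key} with the directions $\dot\psi u_l$, $l>j$, and an exponent $A'$. The contribution of $E$ is bounded by \eqref{Ebound}.

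Put $\Theta=\prod_{i<j}\Lambda_w\circ F_i$. If $j=1$, put $\Theta_1=1$. Otherwise Lemma \ref{FL} below gives a Type I sum $\Theta_0$ for $F_1\cdots F_{j-1}$ with $\|\Theta-\Theta_0\|_1\ll L^{O(1)}e^{-\sqrt L}$, and we put $\Theta_1=\Theta_0^{\le Q}$. Then $[\Theta-\Theta_1]_{u_j,\dots,u_{k+2}}\lesssim1/Q$.

Use Lemma \ref{vN}(b), with the identity map and $g_1=f\circ\psi$, to replace $\Theta$ by $\Theta_1$. The latter is a combination of at most $Q^{d+1}$ characters with coefficients $\ll L^{O(1)}$. For each of them, apply Lemma \ref{vN}(b) to $f$. When $Q$ is a power of $L$, the contribution of $f$ to $\mathcal S_j$ is therefore
\[
\ll N^dL^{O(1)}\big(Q^{-c}+Q^{d+1}L^{-cA'}\big).
\]
Take $Q$ to be a large power of $L$, and then take $A'$ large.
\end{proof}

\section{Analyzing the main term}

\begin{lemma}\label{FL}
Fix $0<\epsilon<1/10$ and $P\in\Z[y_1,\dots,y_r]$ with no fixed prime divisor. Let $g(q)$ be the proportion of zeros of $P$ modulo $q$. There are weights $|\lambda_q|\le1$, supported on $q\mid W$ with $q\le N^\epsilon$, such that for $N^{1/3}\le M\ll N$ and convex $\Omega\subset[-M,M]^r$,
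\begin{gather*}
\sum_{y\in[\pm M]^r}\Big|1_{(P(y),W)=1}-\sum_{q\mid P(y)}\lambda_q\Big|\ll M^re^{-\sqrt L},\\
\#\{y\in\Omega\cap\Z^r:(P(y),W)=1\}=\vol(\Omega)\prod_{p<w}(1-g(p))+O(M^re^{-\sqrt L}).
\end{gather*}
The same weights serve for any fixed finite set of such $P$.
\end{lemma}

\begin{proof}
We have $g(p)<1$, $g(p)\ll1/p$ and $\#\{y\in\Omega:q\mid P(y)\}=g(q)\vol(\Omega)+O(qM^{r-1})$. The fundamental lemma \cite[Lemma 6.3]{IK} supplies $1$-bounded upper and lower sieve weights of level $N^\epsilon$ with
\[
\sum_q\lambda_q^\pm g(q)=\big(1+O(e^{-\epsilon L^{9/10}})\big)\prod_{p<w}(1-g(p)).
\]
Both claims follow, with $\lambda=\lambda^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\chi_i$ be the character of the quadratic field splitting $F_i$ in type (B), and $\chi_i=0$ otherwise. The usual point counts for quadrics and for $\mathrm{SL}_n(\F_p)$ show that the proportion of zeros of $F_i$ modulo $p$ is
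\begin{equation}\label{dens}
g_i(p)=\frac{1+\chi_i(p)}p+O(p^{-2}).
\end{equation}
Two coprime polynomials vanish together on a proportion $O(p^{-2})$ of points. The factor of $\fS$ at $p$ is thus $1-\sum_i\chi_i(p)/p+O(p^{-2})$, and it is positive. By the prime number theorem for the $\chi_i$, the product over $p\ge w$ is $1+O(e^{-c\sqrt{\log w}})$. Now apply Lemma \ref{FL} to $F_1\cdots F_k$.
\end{proof}

\section{Sieves and semiprimes}\label{secB}

In this section $F_j$ has type (B). It is then a rational multiple of $N_{K/\Q}(\psi(x))$, where $K$ is a quadratic field and $\psi$ is a linear polynomial over $K$. Let $\fc$ be the ideal generated by the coefficients of $\psi$. Since $F_j$ has content $1$, Gauss's lemma gives $|F_j(x)|=\Nm(\psi(x)\fc^{-1})$. Fix integral representatives $\fr$ of the ideal classes, and scale $\psi$ so that $\fc$ lies in all of them. We work on $\fc\cong\Z^2$ with $P(z)=N_{K/\Q}(z)/\Nm\fc$. The symbol $*$ denotes Dirichlet convolution of functions of ideals.

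\begin{prop}[Type II]\label{typeII}
There is $t=t(s)\ge s$ with the following property. Let $\alpha,\beta$ be divisor-bounded, with $\alpha$ supported on $X<\Nm\fa\le2X$, where $1\le X\le N$. For some $M\asymp N/\sqrt X$,
\[
[\alpha*\beta]\lesssim\frac1X+\frac XN+\max\|\beta\|_{U^t[M]},
\]
the maximum being over the lattices $\fc\fr^{-1}$.
\end{prop}

Let $D=N^\epsilon$, with $\epsilon>0$ fixed and small in terms of $t$ and $k$. Let $Z=L^J$ with $J$ large. Let $\mathcal P$ be the set of ideals whose norm is a prime in $(Z,2Z]$, and put
\[
\sigma(\fp)=\frac{\Nm\fp}{|\mathcal P|}1_{\fp\in\mathcal P}\ll\log Z,\qquad S\beta=\sigma*\beta.
\]

\begin{lemma}\label{self}
Let $\lambda$ be divisor-bounded and supported on squarefree ideals of norm at most $D^4$. Let $\beta$ be $\lambda*1$ or $\Lambda_w$. On any fixed fractional ideal, for $N^{1/3}\le M\ll N$,
\[
[(1-S)\beta]+\|(1-S)\beta\|_{U^t[M]}+\|(1-S)\Lambda_K\|_{U^t[M]}\lesssim1/Z.
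\]
\end{lemma}

\begin{proof}
We have
\[
(1-S)(\lambda*1)(\fn)=\E_{\fp\in\mathcal P}\sum_\fd\lambda(\fd)\big(1_{\fd\mid\fn}-\Nm\fp\,1_{\fp\fd\mid\fn}\big).
\]
The terms with $\Nm\fp\mid\Nm\fd$ form a divisor-bounded function with $L^1$ norm $\ll L^{O(1)}/Z$. By interpolation its $L^{2^t}$ norm is $\lesssim1/Z$. Apart from a negligible change at $z=0$, the other terms form a Type I sum for the norm form. Each is a multiple of $1_{\fd\mid\fn}(1-\Nm\fp\,1_{\fp\mid\fn})$, all of whose frequencies have order divisible by $\Nm\fp>Z$. Proposition \ref{typeI} with $Q=Z$ now deals with $\lambda*1$.

By inclusion--exclusion, $1_{p\mid\Nm\fn}=1-\prod_{\fp\mid p}(1-1_{\fp\mid\fn})$. So Lemma \ref{FL}, applied in each ideal class, gives $\Lambda_w=\lambda*1+\Delta$, with $\lambda$ as in the statement and $\Delta$ divisor-bounded of mean modulus $\ll L^{O(1)}e^{-\sqrt L}$. Then $\|(1-S)\Delta\|_1\ll ZL^{O(1)}e^{-\sqrt L}$, and interpolation deals with $\Lambda_w$.

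Finally let $\Lambda_K^\flat=\Lambda_K-\Lambda_w$. On $[\pm M]^2$, the function $\fn\mapsto\Lambda_K^\flat(\fn/\fp)$ agrees with an injective linear image of $\Lambda_K^\flat1_{[\pm CM]^2}$, taken on one of finitely many lattices. Expanding the cutoff to $[\pm M]^2$ in characters costs $O(L^2)$. Theorem \ref{Kai} thus gives $\|(1-S)\Lambda_K^\flat\|_{U^t[M]}\ll_AZL^{2-A}$ for every $A$.
\end{proof}

Fix a smooth real function $\chi$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. We use the smooth Selberg weights of \cite[Appendix D]{GT2}:
\[
\nu_D(n)=\Big(\sum_{e\mid n}\mu(e)\chi\Big(\frac{\log e}{\log D}\Big)\Big)^2,\qquad\nu(\fn)=\nu_D(\Nm\fn).
\]
Then $\nu(\OK)=1$, and $\nu(\fn)=0$ for $1<\Nm\fn\le\sqrt D$. Also $\nu=\lambda*1$ with $\lambda$ as in Lemma \ref{self}.

\begin{lemma}\label{sieve}
Let $\fb$ have at most two distinct prime factors and norm at most $N^{6/5}$. Put $G_j=F_j/\Nm\fb$ and $G_i=F_i$ for $i\ne j$. For any $D_i\in\{w,D\}$,
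\[
\sum_{x\in[\pm N]^d,\ \psi x\in\fb\fc}\ \prod_i\nu_{D_i}(G_i(x))\ll\frac{N^d}{\Nm\fb}\prod_i\frac1{\log D_i}.
\]
\end{lemma}

\begin{proof}
If it is soluble, the condition $\psi x\in\fb\fc$ defines a coset of a lattice $\Gamma\supset\Nm\fb\,\Z^d$ of index $\asymp\Nm\fb$. The ideal $\fb\fc$ has a basis of length $O(\sqrt{\Nm\fb})$, so $\Gamma$ has $d$ independent vectors of length $O(N^{3/5})$. Expanding the weights gives at most $D^{2k}$ bounded terms, each periodic modulo $q\Gamma$ for some $q\le D^{2k}$. Hence the sum is
\[
\ll\frac{N^d}{\Nm\fb}\Big(\E\prod_i\nu_{D_i}(G_i(x))+D^{4k}N^{-2/5}\Big),
\]
where the average is over a full period.

Write $\chi(x)=\int\widehat\chi(\xi)e^{-ix\xi}\,d\xi$. By Cauchy--Schwarz,
\[
\nu_{D_i}(n)\ll\int|\widehat\chi(\xi_i)|\prod_{p\mid n,\ p<D_i}h_i(p)\,d\xi_i,\qquad h_i(p)=\min\Big(2,\frac{|\xi_i|\log p}{\log D_i}\Big)^2.
\]
For fixed $\xi_1,\dots,\xi_k$ the average of the product factors over primes. The factors at $p\mid\Nm\fb$ are $O(1)$, and the others are
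\[
1-\sum_{i:\,p<D_i}g_i(p)(1-h_i(p))+O(p^{-2}).
\]
Since $\sum_{p<D_i}h_i(p)/p\ll\log(2+|\xi_i|)$, \eqref{dens} bounds their product by $O(\prod_i(2+|\xi_i|)^{O(1)}/\log D_i)$. The rapid decay of $\widehat\chi$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for type \textup{(B)}]
In this proof $\Lambda$, as a function of ideals, means $\Lambda_K$, and $\log\fn=\log\Nm\fn$. Replacing $\Lambda(\Nm\fn)$ by $\Lambda_K(\fn)$ affects only ideals whose norm is a proper prime power, and costs $L^{O(1)}/N$ in $L^1$.

Let the subscripts $\le$ and $>$ denote restriction to norms at most, or greater than, $N/Z$. Let $\nu'$ be $\nu_\le$ with the unit ideal removed. Write $\Lambda_\le=\Lambda_0+\Lambda'$, where $\Lambda_0$ is the restriction to norms at most $Z$. We have $\nu*\Lambda=\lambda*\log=\nu\log-\nu_1$, where $\nu_1=(\lambda\log)*1$. Therefore
\[
\Lambda=\nu\log-\nu_1-\nu'*\Lambda-\Lambda'*\nu-\mathcal R,\qquad\mathcal R=\nu_>*\Lambda_>-\nu_\le*\Lambda_\le+\nu*\Lambda_0.
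\]
Apply $1-S$, and use $S(\nu\log)=\log\cdot S\nu-(\sigma\log)*\nu$. This gives
\begin{align*}
\Lambda-\Lambda_w={}&\sigma*(\Lambda-\Lambda_w)-\nu'*(1-S)\Lambda-\Lambda'*(1-S)\nu\\
&+\log\cdot(1-S)\nu-(1-S)\nu_1-(1-S)\Lambda_w+E_0,
\end{align*}
where $E_0=(\sigma\log)*\nu-\mathcal R+\sigma*\mathcal R$. Every term is divisor-bounded.

In the first three terms, the first factor is supported on norms in $(Z,N/Z]$. After a dyadic decomposition, Proposition \ref{typeII}, Theorem \ref{Kai} and Lemma \ref{self} show that their seminorms are $\lesssim1/Z$. The next three terms satisfy the same bound by Lemma \ref{self}. To remove the logarithm, write $\log|P|=\int_1^{CN^2}1_{|P|>y}\,dy/y$. On $\cB$ the function $1_{|P|>y}$ is a signed sum of at most four indicators of convex sets, so Lemma \ref{vN}(a) applies.

Let $E$ be the restriction of $E_0$ to $\Nm\fn\ge N^2/Z$. Then $\|E_0-E\|_1\lesssim1/Z$. So $f=\Lambda^\flat\circ P-E$ is tame and $[f]\lesssim L^{-J}$, which suffices for large $J$.

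It remains to prove \eqref{Ebound}. Let $\Lambda_*$ be the restriction of $\Lambda$ to norms in $[1,Z]\cup[N/Z^2,NZ^2]$. On ideals of norm between $N^2/(2Z^2)$ and $O(N^2)$ we have $|\mathcal R|\le\Lambda_**\nu$. Hence, by Mertens' theorem,
\[
|E|\le\gamma*\nu,\qquad\gamma=\sigma\log+\Lambda_*+\sigma*\Lambda_*,\qquad\sum_\fb\frac{\gamma(\fb)}{\Nm\fb}\ll\log Z.
\]
For integers $n$ of size $N^{O(1)}$ we have $\Lambda_w(n)\ll\nu_w(n)\log w$. Likewise $\Lambda(n)\ll\nu_D(n)\log D$ unless $|n|$ is a power of a prime below $D$, and these exceptions contribute $O(DN^{d-1+o(1)})$ to \eqref{Ebound}. Lemma \ref{sieve} bounds the rest by $O(N^dL^{-1}\sum_\fb\gamma(\fb)/\Nm\fb)$, as required.
\end{proof}

\section{Type I estimates}

\begin{proof}[Proof of Proposition \ref{typeI}]
Write each $1_{E_{\iota,p}}$ as its mean, which is $O(1/p)$, plus a $1$-bounded function $\rho_p$ of mean zero. Then $|\rho_p|\le1_{p\mid P}+O(1/p)$. On expanding, $f=\sum_ef_e$, where $f_e$ is a combination of products $\prod_{p\mid e}\rho_p$ with coefficients of total modulus $\ll L^{O(1)}\tau(e)^{O(1)}$. Every character in $f_e$ has order exactly $e$, so $f-f^{\le Q}=\sum_{e>Q}f_e$.

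By \eqref{box} and H\"older's inequality,
\[
[f-f^{\le Q}]^{2^s}\le\sum_{(e_\omega):\,e_\omega>Q}\E_{y,h^0,h^1}\prod_\omega\mathcal C^{|\omega|}f_{e_\omega}(y_\omega),\qquad y_\omega=y+\sum_lh_l^{\omega_l}v_l.
\]
Let $m$ be the least common multiple of the $e_\omega$. For each choice of products, passing to the complete average modulo $m$ costs $O(mN^{-1/3})$. As $m\le N^{1/64}$, these errors total $O(N^{-1/4})$.

The complete average factors over $p\mid m$. The factor at $p$ vanishes if $p$ divides just one $e_\omega$. Otherwise it is $O(p^{-2})$, because $P(y_\omega)$ and $P(y_{\omega'})$ are coprime polynomials for $\omega\ne\omega'$. Indeed, if $\omega_l\ne\omega'_l$, then every irreducible factor of the first involves $h_l^{\omega_l}$, while the second does not involve it. Thus
\[
[f-f^{\le Q}]^{2^s}\ll L^{O(1)}\sum_{m>Q}\frac{\tau(m)^{O(1)}}{m^2}+N^{-1/4}\lesssim\frac1Q.
\]
The same calculation applies to $U^t[M]$, with $y_\omega=y+\omega\cdot h$ and the variables in a convex body of size $M$. For the fourth moment of $\sum_e|f_e|$ it gives local factors $O(1/p)$, and hence the bound $L^{O(1)}$. This proves tameness.
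\end{proof}

\section{Type II estimates}

In this section, $*$ between measures is additive convolution. We use the concatenation theorem of Kravitz, Kuca and Leng \cite{KKL} as formulated by Green and Sawhney.

\begin{thm}[{\cite[Lemma 5.5, Corollary 5.3]{GS}}]\label{GSconc}
Let $f:\Z\to\mathbb C$ be $1$-bounded and let $0<\delta<1/2$. Suppose that $f$ and the given symmetric probability measures are supported in $[\pm M]$.
\begin{itemize}
\item[(a)] If $\E_{i\in I}\|f\|^{2^s}_{\mu_{1,i},\dots,\mu_{s,i}}\ge\delta$, then $\E_{i_1,\dots,i_m\in I}\|f\|_{\mathcal L}^{2^{|\mathcal L|}}\ge\delta^{O_s(1)}$ for some $m=m(s)$. Here $\mathcal L$ lists the measures $\mu_{j,i_{k_1}}*\dots*\mu_{j,i_{k_4}}$ with $j\le s$ and $1\le k_1<\dots<k_4\le m$.
\item[(b)] If $\|f\|_{\mu_1,\dots,\mu_s}\ge\delta$ and $\|\mu_j\|_{\ell^2}^2\le T/M$ for all $j$, where $T\ge1$, then $\|f\|_{U^{2s}}\gg(\delta/T)^{O_s(1)}$.
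\end{itemize}
\end{thm}

\begin{lemma}\label{conc}
Let $n\in\{1,2\}$ and $0\le\theta\le1$. Let the $1$-bounded function $f$ and the symmetric probability measures $\mu_{j,i}$ be supported in $[\pm O(M)]^n$. Suppose that, for all $j\le s$ and $T\ge1$,
\begin{equation}\label{spread}
\mathbb P_{i_1,\dots,i_4}\big(\|\mu_{j,i_1}*\dots*\mu_{j,i_4}\|_{\ell^2}^2>TM^{-n}\big)\ll L^{O(1)}T^{-1/2}+\theta.
\end{equation}
Then $\E_i\|f\|^{2^s}_{\mu_{1,i},\dots,\mu_{s,i}}\lesssim\|f\|_{U^t}+\theta$ for some $t=t(s)$.
\end{lemma}

\begin{proof}
For large $C$, the map $(x,y)\mapsto x+\lceil CM\rceil y$ preserves all the additive relations involved, so we may take $n=1$. Call the left side $\delta$ and apply (a). Unless $\theta\gg\delta^{O(1)}$, \eqref{spread} with $T=(L/\delta)^{O(1)}$ leaves a tuple for which $\|f\|_{\mathcal L}\gg\delta^{O(1)}$ and every measure in $\mathcal L$ has squared norm at most $T/M$. Now apply (b).
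\end{proof}

The next lemma treats linear patterns with random slopes. We use it again in \S\ref{secsym}.

\begin{lemma}\label{slopes}
Let $[K:\Q]=n\le2$, identify $\OK$ with $\Z^n$, and fix nonzero homomorphisms $c_1,\dots,c_l:\Z^s\to\OK$, $l\ge2$. Let $H,Y\ge1$ satisfy $H\ll Y^2$ and $M=HY\le N^{O(1)}$. Let $f$ and $f_{h,i}$ be $1$-bounded, with $f$ supported in $[\pm O(M)]^n$, and let $I_h\subset[\pm Y]^n$ be boxes. For some $t=t(l)$,
\[
\E_{h\in[\pm H]^s}\frac1{(MY)^n}\Big|\sum_b\sum_{a\in I_h}f(b)\prod_{i=1}^lf_{h,i}(b+c_i(h)a)\Big|\lesssim\|f\|_{U^t}+\frac1H.
\]
\end{lemma}

\begin{proof}
Fix $h$. Substitute $a-\sum x_i$ for $a$ and $b+\sum c_i(h)x_i$ for $b$, and average over $x_i\in[\pm Y]^n$. Only $|a|\ll Y$ and $|b|\ll M$ contribute, and the argument of $f_{h,i}$ does not depend on $x_i$. Expand $1_{I_h}$ in characters and use \eqref{box}. The term for $h$ is then $\ll L^n\|f\|_{\mu_{1,h},\dots,\mu_{l,h}}$, where $\mu_{i,h}$ is the law of $c_i(h)x_i$. It remains to check \eqref{spread} with $\theta=1/H$. Fix $i$ and drop it from the notation.

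Suppose first that the image of $c$ has rank $n$, so that each value of $c(h)$ has probability $O(H^{-n})$. Discard the $h$ with $c(h)=0$, and put $\rho=\E_h1_{c(h)\ne0}\,\mu_h*\mu_h$. The remaining quadruples contribute $\rho^{*4}(0)$ to the mean of the squared norm in \eqref{spread}. We have $\rho(0)\ll Y^{-n}$, and $\rho(b)\ll M^{-n}L\,\tau(b\OK)$ for $b\ne0$. Separating the mass at zero gives
\[
\rho^{*4}(0)\le\rho(0)^4+16\sum_{b\ne0}\rho(b)^2\ll L^{O(1)}M^{-n},
\]
since $M\ll Y^3$. By Markov's inequality the probability in \eqref{spread} is $\ll L^{O(1)}/T+1/H$.

Otherwise $n=2$ and $c(h)=c'(h)v$, with $v$ fixed and $c'$ integer-valued. Then $\mu_h$ is the image of $\mu'_h\otimes\mu'_h$ under multiplication by $v$, where $\mu'_h$ is the corresponding measure for $c'$ on $\Z$. Apply the previous case over $\Q$, with $T^{1/2}$ in place of $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeII}]
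We may assume that $\alpha$ is supported on one ideal class. Write $\fa\fr=(a)$, where $a$ has size $\asymp\sqrt X$ in both embeddings, and put $\fc'=\fc\fr^{-1}\subset\OK$. Then $\fa\mid z\fc^{-1}$ exactly when $z=ab$ with $b\in\fc'$, and the cofactor is $b\fc'^{-1}$. Restrict $\beta$ to the box of radius $M=CN/\sqrt X$ in $\fc'$, and extend it by zero to $K$. On $\cB$ we then have $\alpha*\beta=\sum_a\alpha(\fa)\beta(\cdot/a)$.

Assume first that $|\beta|\le1$. Put $q=|N_{K/\Q}(a)|\asymp X$, $a^*=q/a\in\OK$ and $H=\lceil N/X\rceil+1$. In the definition of $[\beta(\cdot/a)]$, write $h=h_0+qk$ with $h_0\in[0,q)^s$ and $k\in[\pm H]^s$, absorbing the range of $h$ into the cut function. The argument of $\beta$ becomes $b+a^*\sum k_jv_j$, where $b=(y+h_0\cdot\bv)/a$. Only $b\in\fc'$ with $|b|\ll M$ contribute. So \eqref{box} and H\"older's inequality give
\[
[\beta(\cdot/a)]\ll X^{-1}\|\beta\|_{\mu_{1,a^*},\dots,\mu_{s,a^*}},
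\]
where $\mu_{j,a}$ is the law of $kav_j$ for $k$ uniform in $[\pm H]$. By Cauchy--Schwarz and positivity, for some $Y\asymp\sqrt X$,
\begin{equation}\label{avg}
[\alpha*\beta]\lesssim\E_{a\in[\pm Y]^2}\|\beta\|^{2^s}_{\mu_{1,a},\dots,\mu_{s,a}}.
\end{equation}
Note that $HY\asymp M$.

\emph{Case $H\le Y^2$.} Expand the norm and put $h=k^1-k^0$. The right side of \eqref{avg} is
\[
\ll\E_{h\in[\pm2H]^s}M^{-2}\Big|\sum_b\E_a\prod_\omega\mathcal C^{|\omega|}\beta\Big(b+a\sum_j\omega_jh_jv_j\Big)\Big|\lesssim\|\beta\|_{U^t}+\frac1H
\]
by Lemma \ref{slopes}.

\emph{Case $H>Y^2$.} We check \eqref{spread} with $\theta=1/Y$. Convolving with a probability measure does not increase the $\ell^2$ norm, so the squared norm in \eqref{spread} is
\[
\ll H^{-3}\#\{k\in[\pm2H]^3:k_1a_1+k_2a_2+k_3a_3=0\}.
\]
Outside an event of probability $O(1/Y)$, the $a_i$ span $K$. The solutions are then the multiples of a primitive $\kappa\in\Z^3$ with $|\kappa|\ll Y^2$, and there are $O(H/|\kappa|)$ of them. The two coordinate rows of $(a_1,a_2,a_3)$ are independent vectors of size at most $Y$ in the lattice $\kappa^\perp$. That lattice therefore contains $O(Y^2/|\kappa|)$ vectors of this size. The spanning triples thus contribute
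\[
\ll H^{-3}Y^{-6}\sum_{0<|\kappa|\ll Y^2}\frac H{|\kappa|}\cdot\frac{Y^4}{|\kappa|^2}\ll\frac L{M^2}
\]
to the mean. Markov's inequality and Lemma \ref{conc} show that \eqref{avg} is $\lesssim\|\beta\|_{U^t}+1/Y$.

For $1$-bounded $\beta$ we have now shown that $[\alpha*\beta]\ll L^{O(1)}\vartheta^c$, where $\vartheta=1/X+X/N+\|\beta\|_{U^t}+e^{-\sqrt L}$. For divisor-bounded $\beta$ we may assume $\vartheta\le1$. Let $\beta_2$ be the part of $\beta$ of modulus exceeding $T=\vartheta^{-c/2}$. A high fixed moment gives $\|\beta_2\|_{2^t}\ll L^{O(1)}\vartheta$, and this bounds both $\|\beta_2\|_{U^t}$ and $[\alpha*\beta_2]$ by $L^{O(1)}\vartheta$. Applying the bounded case to $(\beta-\beta_2)/T$ yields $[\alpha*\beta]\ll L^{O(1)}\vartheta^{c/2}$.
\end{proof}

\begin{rem}
The exchange of variables in the first case is needed. When $H$ is a power of $L$, a sum of boundedly many progressions of length $H$ is far too small to satisfy \eqref{spread}. The threefold convolution bound in the Type I argument of \cite{AW} meets the same difficulty in this range, and we do not use it.
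\end{rem}

\section{Forms with many symmetries}\label{secsym}

\begin{prop}\label{sym}
Let $P$ be $y$, or a primitive nondegenerate diagonal quadratic form over $\Z$ in $r\ge3$ variables, or the $n\times n$ determinant with $n\ge3$. Let $M=N^{\deg P}$, and let $g:\Z\to[-1,1]$ be supported in $[\pm O(M)]$. Then $[g\circ P]_\bv\lesssim\|g\|_{U^t}$ for some $t=t(r,s)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{key} for types \textup{(L), (Q), (D)}]
After diagonalizing and scaling, $F_j=\lambda P(\psi x)+c$ with $\psi$ integral and $P$ as above. Extend $\Lambda^\flat$ by zero to $\Q$, and put $f=\Lambda^\flat(\lambda P+c)$. On $\cB$ we have $f=CL\,g\circ P$, where $C$ is a large constant and
\[
g(m)=(CL)^{-1}(\Lambda^\flat1_{[\pm CM]})(\lambda m+c).
\]
Up to scaling, $g$ is an affine copy of the restriction of $\Lambda^\flat1_{[\pm CM]}$ to a fixed residue class. Detecting the class with characters, Theorem \ref{Kai} gives $\|g\|_{U^t}\ll_AL^{-A}$. Now use Proposition \ref{sym}.
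\end{proof}

Choose a prime $p\asymp N$ with $p/N$ sufficiently large, and let $G=\F_p^r$. Let $\Phi:G\to[-1,1]$ be the image of $(g\circ P)1_\cB$. For a list $\bV=(V_1,\dots,V_s)$ of subspaces of $G$, put
\[
\|\phi\|_\bV^{2^s}=\E_{x\in G}\E_{h_j\in V_j}\prod_\omega\mathcal C^{|\omega|}\phi(x+\omega\cdot h).
\]
This translation-invariant seminorm is symmetric in the $V_j$, and does not decrease when a $V_j$ is replaced by a subspace of itself. Let $\cA(\bV)$ be the convex hull of the dual functions
\[
x\mapsto\E_{h_j\in V_j}\prod_{\omega\ne0}f_\omega(x+\omega\cdot h),\qquad|f_\omega|\le1.
\]
The Gowers--Cauchy--Schwarz inequality gives $|\E f\phi|\le\|f\|_\bV$ for $\phi\in\cA(\bV)$. The class $\cA(\bV)$ grows when the list is extended, and is closed under translation and conjugation. It is also closed under products, as one sees by writing the second averaging variable as $h+k$ (compare \cite[\S6]{GT1}). For $s\ge2$ it contains the characters, since $x=(x+h_1)+(x+h_2)-(x+h_1+h_2)$.

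The following is an elementary version, for dual functions, of the concatenation phenomenon of Tao and Ziegler \cite{TZ}; see also \cite{KKL}.

\begin{lemma}\label{pair}
If $\phi\in\cA(\bV)$, then $\|\phi\|_{W_1,\dots,W_l}^{2^l}\le\|\phi\|_{(V_i+W_j)_{i,j}}$ for any subspaces $W_1,\dots,W_l$.
\end{lemma}

\begin{proof}
For a subspace $W$, write $\bV+W=(V_i+W)_i$ and $\phi_W(x)=\E_{y\in W}\phi(x+y)$. Then
\[
\|\phi\|_W^2=\E\,\overline{\phi_W}\phi\le\|\phi_W\|_\bV=\|\phi_W\|_{\bV+W}\le\|\phi\|_{\bV+W}.
\]
Let $\mathbf X$ be a list of $m$ subspaces. The multiplicative derivatives $\Delta_h\phi=\prod_\omega\mathcal C^{|\omega|}\phi(\cdot+\omega\cdot h)$ along $\mathbf X$ also lie in $\cA(\bV)$. So, by H\"older's inequality,
\[
\|\phi\|_{W,\mathbf X}^{2^{m+1}}=\E_h\|\Delta_h\phi\|_W^2\le\E_h\|\Delta_h\phi\|_{\bV+W}\le\|\phi\|_{\bV+W,\mathbf X}^{2^m}.
\]
Apply this to each $W_j$ in turn.
\end{proof}

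\begin{lemma}\label{family}
Suppose $\deg P\ge2$. For every large $X$ there is a nonempty finite family $(\gamma_u)_{u\in\mathcal U}$ in $\mathrm{GL}_r(\Q)$, with $P\circ\gamma_u=P$ and $\det\gamma_u=\pm1$, such that:
\begin{itemize}
\item[(i)] the entries of $\gamma_u^{\pm1}$ are $O(1)$ and have denominators at most $X^{O(1)}$;
\item[(ii)] for each sign, the lattices $\Gamma_u^\pm=\Z^r\cap\gamma_u^{\pm1}\Z^r$ satisfy $\E_{u,u'}[\Z^r:\Gamma_u^\pm+\Gamma_{u'}^\pm]=1+O(X^{-c})$;
\item[(iii)] if $p$ exceeds a fixed power of $X$, then $\mathbb P_u(\ell(\gamma_uv)=0)\ll X^{-c}$, uniformly over nonzero $v\in G$ and nonzero linear forms $\ell$ on $G$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a closed box in $\mathbb R^r$ on which $P$ does not vanish. Consider the integer points $u$ of its dilate by $X$ for which $P(u)$ has no prime factor below $X^\kappa$. For small fixed $\kappa$, the fundamental lemma and \eqref{dens} give $\gg X^r/\log X$ such points. Each $P(u)$ has $O(1)$ divisors. By the Schwartz--Zippel lemma, (iii) will follow once $P(u)\ell(\gamma_uv)$ is seen to be a nonzero polynomial in $u$ of bounded degree.

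\emph{Quadratic forms.} Let $\mathcal U$ consist of the primitive $u$ among these points; this removes $O(X^{r-\kappa})$ of them. Put $\langle u,y\rangle=P(u+y)-P(u)-P(y)$, and take the reflections
\[
\gamma_uy=y-\frac{\langle u,y\rangle}{P(u)}u.
\]
Then (i) is clear. The polynomial $P(u)\ell(v)-\langle u,v\rangle\ell(u)$ is nonzero, because $P$ has rank at least three modulo $p$ and the second term is a nonzero product of linear forms. This gives (iii).

Both $\Gamma_u^\pm$ equal $\{y:P(u)\mid\langle u,y\rangle\}$, which has cyclic quotient. So the index $e$ in (ii) divides $P(u)$, and $\langle u,\cdot\rangle$ and $\langle u',\cdot\rangle$ have the same kernel modulo $e$. As $e$ is coprime to twice the coefficients of $P$, we get $u'\in\Z u+e\Z^r$. Any two vectors of this lattice have all their $2\times2$ minors divisible by $e$. Its successive minima therefore satisfy $\lambda_1\lambda_2\gg e$ and $\lambda_3\gg\sqrt e$. Either it contains at most two primitive vectors of size $O(X)$, or $\lambda_2\ll X$ and it contains $\ll\prod_i(1+X/\lambda_i)\ll X^re^{-3/2}$ vectors of that size. Since $e\ll X^2$, the latter bound covers both cases. For each $u$,
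\[
\E_{u'}\,e1_{e>1}\ll\log X\sum_{e\mid P(u),\ e>1}e^{-1/2}\ll X^{-\kappa/3}.
\]

\emph{Determinants.} Let $\mathcal U$ consist of those matrices $u$, among the points above, for which $\Z^n/u\Z^n$ is cyclic. The others have corank at least two modulo a prime $\ge X^\kappa$. By Ekedahl's sieve \cite[Theorem 3.3]{Bh}, only $O(X^{r-\kappa})$ points of size $O(X)$ lie on a fixed subscheme of codimension at least two modulo some such prime. Take
\[
\gamma_uy=u\,y\,(u^\top)^{-1}.
\]
Again (i) is clear. The Smith form of $u$ is $\mathrm{diag}(1,\dots,1,q)$ with $q=|\det u|$, so $\Z^r/\Gamma_u^\pm\cong(\Z/q\Z)^{n-1}$. Also $\Gamma_u^+\supset uM_n(\Z)$ and $\Gamma_u^-\supset M_n(\Z)u^\top$. Put $e=[\Z^n:u\Z^n+u'\Z^n]$. The quotient by $\Gamma_u^\pm+\Gamma_{u'}^\pm$ has $n-1$ generators and is killed by $e$, so its order is at most $e^{n-1}$.

Given $u$ and $e\mid q$, the columns of $u'$ lie in the unique lattice of index $e$ containing $u\Z^n$. This lattice has $n$ independent vectors of size $O(X)$, and hence $O(X^n/e)$ vectors of that size. Thus
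\[
\E_{u'}\,e^{n-1}1_{e>1}\ll\log X\sum_{e\mid q,\ e>1}e^{-1}\ll X^{-\kappa/2}.
\]

For (iii), write $\ell(y)=\operatorname{tr}(m^\top y)$ and work over $\overline{\F}_p$. Generic vectors $a,b$ satisfy $vb\notin\langle a\rangle$ and $ma\notin\langle b\rangle$. If $u$ has kernel $\langle a\rangle$ and image $b^\perp$, then $\operatorname{adj}u$ is a nonzero multiple of $ab^\top$. So $\ell(uv(\operatorname{adj}u)^\top)$ is a nonzero multiple of $(ma)^\top u(vb)$. We can choose $u$ so that $u(vb)$ is any nonzero vector of $b^\perp$, so this polynomial does not vanish identically.
\end{proof}

\begin{lemma}\label{grow}
Suppose $\deg P\ge2$ and $1\le m<r$. Let $\bV$ be a list of $s\ge2$ subspaces of dimension at least $m$. If $\phi\in\cA(\bV)$ and $|\E\Phi\phi|\ge\delta=N^{-o(1)}$, then $\|\phi\|_{\bV'}\ge(\delta/L)^{O(1)}$ for some list $\bV'$ of $s^2$ subspaces of dimension at least $m+1$.
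\end{lemma}

\begin{proof}
Use Lemma \ref{family} with $X=(L/\delta)^C=N^{o(1)}$, where $C$ is large. Let $q_u$ be the common index of $\Gamma_u^\pm$, and let $\phi_0=\phi1_\cB$, viewed on $\Z^r$. On a box of size $\asymp N$, the mean of $q_uq_{u'}1_{\Gamma_u^\pm\cap\Gamma_{u'}^\pm}$ is $[\Z^r:\Gamma_u^\pm+\Gamma_{u'}^\pm]+O(N^{-1/2})$. So (ii) gives $\|\E_uq_u1_{\Gamma_u^-}-1\|_2\ll X^{-c/2}$. Insert this weight and substitute $x=\gamma_uy$, which preserves $P$:
\[
\delta N^r\ll\Big|\sum_xg(P(x))\,\E_uq_u1_{\Gamma_u^+}(x)\phi_0(\gamma_u^{-1}x)\Big|.
\]
By (i), $x$ lies in a box $\cB'$ of radius $O(N)$. Cauchy--Schwarz gives
\[
\delta^2N^r\ll\E_{u,u'}q_uq_{u'}\Big|\sum_{x\in\cB'\cap\Gamma_u^+\cap\Gamma_{u'}^+}\phi_0(\gamma_u^{-1}x)\overline{\phi_0(\gamma_{u'}^{-1}x)}\Big|.
\]
By (ii), pairs with $\Gamma_u^++\Gamma_{u'}^+\ne\Z^r$ contribute $O(X^{-c}N^r)$. Each other term is $O(N^r)$. By (iii) we may therefore also discard the pairs with $\gamma_{u'}V_j\subset\gamma_uV_i$ for some $j$ and some $V_i\ne G$. For one of the remaining pairs, the inner sum has modulus at least $X^{-O(1)}N^r$.

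Since $p/N$ is large, we may read this sum in $G$. Its cutoff
\[
1_{\cB'\cap\Gamma_u^+\cap\Gamma_{u'}^+}(x)\,1_\cB(\gamma_u^{-1}x)\,1_\cB(\gamma_{u'}^{-1}x)
\]
has Fourier coefficients of total modulus $(XL)^{O(1)}$, because the first set is a disjoint union of $X^{O(1)}$ products of progressions. Hence, with $\gamma=\gamma_u^{-1}\gamma_{u'}$, some character $\chi$ satisfies
\[
\big|\E_y\phi(y)\chi(y)\overline{\phi(\gamma^{-1}y)}\big|\ge(\delta/L)^{O(1)}.
\]
The product of the last two factors lies in $\cA(\gamma\bV)$, so $\|\phi\|_{\gamma\bV}\ge(\delta/L)^{O(1)}$. Lemma \ref{pair} gives the result with $\bV'=(V_i+\gamma V_j)_{i,j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sym}]
Extend $h$ to $\F_p^s$, absorbing its original range into the cut function. By \eqref{box},
\[
[g\circ P]\ll\|\Phi\|_{\langle v_1\rangle,\dots,\langle v_s\rangle}.
\]
If $r=1$, the right side is $O(\|g\|_{U^s}L)$ and we are done. Otherwise we may assume $[g\circ P]\ge e^{-\sqrt L}$.

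\emph{Enlarging the directions.} We use the dual function replacement of Peluse and Prendiville \cite{PP}, called stashing in \cite{Ma}. Suppose $\|\Phi\|_\bV\ge\delta=N^{-o(1)}$, where all $V_j$ have dimension at least $m$ and $1\le m<r$. The $2^s$-th power of this norm is $\E_{x,h}\prod_\omega f_\omega(x+\omega\cdot h)$ with every $f_\omega=\Phi$.

Viewed from a vertex $\omega\ne0$ carrying $\Phi$, such an average is $\E\Phi\phi$ for some $\phi\in\cA(\bV)$. By Lemma \ref{grow}, some $\|\phi\|_{\bV'}$ is large. Expanding that norm gives $\phi_\omega\in\cA(\bV')$ with $|\E\phi_\omega\phi|\ge(\delta/L)^{O(1)}$. So we may replace $f_\omega$ by $\phi_\omega$ and keep the average large. Do this at each $\omega\ne0$ in turn.

The function $\E_h\prod_{\omega\ne0}\phi_\omega(x+\omega\cdot h)$ lies in $\cA(\bV'')$, where $\bV''$ joins all the lists $\bV'$ obtained. Thus $\|\Phi\|_{\bV''}\ge(\delta/L)^{O(1)}$, and all subspaces in $\bV''$ have dimension at least $m+1$. After $r-1$ rounds they all equal $G$. Consequently, for any subspace $V$,
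\[
[g\circ P]\lesssim\|\Phi\|_{G,\dots,G}\le\|\Phi\|_{V,\dots,V},
\]
with a bounded number of entries, which we again call $s$.

\emph{Quadratic forms.} Write $P=\sum a_iy_i^2=a_1y_1^2+P'(y')$, and let $V$ be the first coordinate axis. Then
\[
\|\Phi\|^{2^s}_{V,\dots,V}\ll\E_{y'}\Psi(P'(y')),\qquad\Psi(m)=\|x\mapsto g(m+a_1x^2)\|_{U^s[R'N]}^{2^s}\ll1.
\]
By Cauchy--Schwarz, an equation $a_2x_1x_2+a_3x_3x_4=m$ has at most as many solutions of size $O(N)$ as $x_1x_2=x_3x_4$, namely $O(N^2L)$. Factoring differences of squares, we find
\begin{equation}\label{collQ}
\mathbb P(P'(y')=P'(y''))\ll L/N^2.
\end{equation}
Hence $(\E_{y'}\Psi(P'(y')))^2\ll LN^{-2}\sum_m\Psi(m)$. Substituting $b=m+a_1x^2$ gives
\[
\sum_m\Psi(m)\ll N^{-s-1}\sum_{|h|\ll N}\Big|\sum_b\sum_{x\in I_h}g(b)\prod_{\omega\ne0}g\big(b+2a_1(\omega\cdot h)x+a_1(\omega\cdot h)^2\big)\Big|
\]
for some intervals $I_h\subset[\pm R'N]$. Lemma \ref{slopes}, with $K=\Q$ and $H=Y\asymp N$, completes this case.

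\emph{Determinants.} Let $V$ be the matrices supported on the first row. Write $\det y=\mathbf c\cdot x$, where $x$ is the first row and $\mathbf c$ depends on the other rows $y'$. Let $\mu_{\mathbf c}$ be the law of $\mathbf c\cdot x$ for $x$ uniform in $[\pm2R'N]^n$. In the expansion of the norm, the factors other than that at $\omega=(1,\dots,1)$ form a cut function. So \eqref{box} and H\"older's inequality give
\begin{align*}
\|\Phi\|_{V,\dots,V}^{2^s}&\ll\E_{y'}\sum_b\mu_{\mathbf c}(b)\Big\|h\mapsto g\Big(b+\sum_j\mathbf c\cdot h_j\Big)\Big\|_\square\\
&\ll\E_{y'}\min\big(1,\ M^{1/2}\|\mu_{\mathbf c}\|_{\ell^2}\|g\|_{\mu_{\mathbf c},\dots,\mu_{\mathbf c}}\big).
\end{align*}
There are $O(N^{n^2-n}L)$ singular integer matrices of size $O(N)$, by Katznelson \cite{Kz}. Hence
\begin{equation}\label{collD}
\E_{y'}\|\mu_{\mathbf c}\|_{\ell^2}^2\ll L/M.
\end{equation}
If $\|\Phi\|_{V,\dots,V}=\delta$, Markov's inequality provides $y'$ with $M\|\mu_{\mathbf c}\|_{\ell^2}^2\le(L/\delta)^{O(1)}$ and $\|g\|_{\mu_{\mathbf c},\dots,\mu_{\mathbf c}}\ge(\delta/L)^{O(1)}$. Theorem \ref{GSconc}(b) finishes the proof.
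\end{proof}

This completes the proof of Theorem \ref{thmA}.

\part{Two applications}

\section{Mean squares and minors}

A standard polynomial is a proper prime power, up to sign, at only $O(N^{d-1/3})$ points of $[\pm N]^d$. This is clear for type (L), and follows from the divisor bound for type (B). For the other types it follows by Cauchy--Schwarz from \eqref{collQ} and \eqref{collD}. So if $\fS>0$, Theorem \ref{thmA} gives $\gg N^d/L^k$ points of $[1,N]^d$ at which all the $F_i$ are prime. A hypersurface contains only $O(N^{d-1})$ such points, so they are Zariski dense.

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $p_i=1+m!\,x_i$. Consider the means over all nonempty $I$, and the mean squares over all $I$ with $|I|\ge2$. These are standard polynomials in $\Z[x_1,\dots,x_m]$. Their radicals are $\{\sum_{i\in I}x_i=0\}$ and $\{x_i=0\text{ for }i\in I\}$ respectively, and these are pairwise distinct. All the polynomials equal $1$ at $x=0$, so $\fS>0$. Zariski density lets us take the $p_i$ distinct.
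\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
A minor of a generic matrix is standard, and its radical consists of the matrices vanishing on the corresponding submatrix. Distinct minors therefore have distinct radicals. The principal minors all equal $1$ at the identity, which proves the first claim.

For the second, let $q$ be the product of all minors of $M_0$, and let $x$ be a generic matrix. Divide each minor of $M_0+qx$ by the corresponding minor of $M_0$. The quotients are standard polynomials with integer coefficients and distinct radicals, and all equal $1$ at $x=0$. Hence $\fS>0$.
\end{proof}

\end{document}
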